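\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
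\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{Unramified Galois groups of order divisible by every integer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a number field $K$ whose maximal everywhere unramified extension has degree divisible by every positive integer. More precisely, a Frobenius element at a suitable prime generates a copy of $\widehat{\Z}$ in $\pi_1(\Spec \cO_K)$. This is an analogue, with no ramification allowed, of a theorem of Chenevier and Clozel. The extensions come from torsion in the Jacobians of cyclic covers of Shimura curves, and the covers come from Hilbert modular forms which are residually reducible at $5$. We also show that if tame ramification is allowed above $3$, then infinitely many of the groups $\PSL_2(\F_{5^n})$ occur as composition factors.
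\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a number field and let $K^{\ur}$ be its maximal everywhere unramified extension. Golod and Shafarevich \cite{GS} showed that $\Gal(K^{\ur}/K)$ can be infinite, but little is known about this group when it is. The Fontaine--Mazur conjecture \cite{FM} predicts that all of its $p$-adic representations have finite image, so it appears to be out of reach of algebraic geometry and automorphic forms. In this paper we use both to prove the following result.

\begin{theorem}\label{main}
There exist a number field $K$ and a prime $\mathfrak q$ of $K$ such that the residue field of $K^{\ur}$ at any prime above $\mathfrak q$ is algebraically closed. Equivalently, a Frobenius element at $\mathfrak q$ generates a closed subgroup of $\Gal(K^{\ur}/K)$ isomorphic to $\widehat{\Z}$.
\end{theorem}

\begin{cor}\label{cor_main}
For this field $K$, every positive integer $m$ divides $[K^{\ur}:K]$, and some finite unramified extension of $K$ has an ideal class of order $m$. Every Sylow subgroup of $\Gal(K^{\ur}/K)$ is infinite.
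\end{cor}

The closest earlier results are those of Chenevier \cite{Che} and Chenevier--Clozel \cite{CC}, which answer a question of Milne. They show that if $S$ contains at least two primes, then the maximal extension of $\Q$ unramified outside $S \cup \{\infty\}$ is dense in $\overline{\Q}_q$ for each $q \in S$. In particular its degree is divisible by every integer. Their fields are cut out by $p$-adic representations, and are infinitely wildly ramified. In the unramified case the Golod--Shafarevich method produces infinite $p$-class field towers, but only for primes $p$ dividing the class number. We know of no earlier example in which infinitely many primes divide $[K^{\ur}:K]$.

We do not know whether the large primes in Theorem \ref{main} come from abelian or non-abelian composition factors. If a little tame ramification is allowed, we can produce non-abelian ones.

\begin{theorem}\label{tame}
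There exists a number field $K$ with the following property. Let $K'$ be the maximal extension of $K$ which is tamely ramified above $3$ and unramified elsewhere. Then $\PSL_2(\F_{5^n})$ is a composition factor of $\Gal(K'/K)$ for infinitely many $n$.
\end{theorem}

In particular, a Galois extension of $\Q$ of bounded root discriminant can have infinitely many non-isomorphic non-abelian composition factors.

Our starting point is the paper of Khare and Thorne \cite{KT}, which proves cases of the Fontaine--Mazur conjecture using the mod $5$ Galois representations of Hilbert modular forms and the bad reduction of Shimura curves. We use the same objects to construct extensions. We prove no new automorphy lifting theorem, and no new case of that conjecture.

Here is the basic mechanism. Let $F$ vary in an infinite tower of totally real fields which has bounded ramification, and bounded local degrees at $p$. Let $A$ be an abelian variety over $F$ with split toric reduction at the places above $p$. The module $A[p]$ is then locally trivialized by the $p$th roots of the elements of one fixed $p$-adic field, however large $A$ and $F$ may be. Suppose that $A$ is also semistable, and has good reduction outside a fixed set of rational primes. Then a single base change removes the ramification of all these modules at once.

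The difficulty is to prove that the resulting extensions are large. The usual way to force a large image is to impose inertia of large order, as in \cite{Wie} and \cite{KLS}. This is how we prove Theorem \ref{tame}, but it is excluded in Theorem \ref{main}. We must prescribe a Frobenius element instead.

We do this using a Shimura curve $X$ which has totally degenerate reduction at a place $v$ with large residue field $\F_Q$. Each component of the special fibre is a projective line with nodes at $\bbP^1(\F_Q)$. An \'etale $\Z/5\Z$-cover $Y \to X$ therefore has components of the form $y^5 = \prod (z - a)^{e_a}$ with $a \in \F_Q$, and Frobenius can act on the mod $p$ cohomology of such a curve with order divisible by any given integer. For a general cover, however, the Jacobian of $Y$ does not have toric reduction above $p$. We need $Y \to X$ to come from a cover of dual graphs at \emph{every} place above $p$, while having prescribed branching at $v$.

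We find such covers in an Eisenstein eigenspace of $H^1(X, \F_5)$. The Galois character of the eigenspace determines the places at which a class comes from the dual graph, by the comparison of Frobenius eigenvalues that underlies Mazur's principle (see \cite{Rib}). The Ramanujan bound shows that, after a fixed increase in level, the Hecke translates of one class realize every branching pattern on one component.

It remains to find a tower in which $Q$ is unbounded. Cutting down a tame tower to bound its ramification, as in \cite{HMR}, may leave a given Frobenius element of finite order. We control this by a calculation with leading terms, in the spirit of Anick \cite{Ani} and of Labute's mild groups \cite{Lab}.

The paper is arranged as follows. We fix notation in \S \ref{sec_notation} and prove two group-theoretic lemmas in \S \ref{sec_groups}. In \S \ref{sec_aux} we construct the tower, the curves over finite fields, and an elliptic curve which supplies the Eisenstein classes. The covers of Shimura curves are constructed in \S \ref{sec_shimura}, and the fields which they cut out are studied in \S \ref{sec_galois}. Theorem \ref{tame} is proved in \S \ref{sec_tame}, and Theorem \ref{main} in \S \ref{sec_main}.

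\section{Notation and normalizations}\label{sec_notation}

\paragraph*{Galois groups.} Number fields are subfields of $\overline{\Q}$. We write $G_L$ for the absolute Galois group of a field $L$, $\epsilon$ for the $5$-adic cyclotomic character, and $\overline{\epsilon}$ for its reduction. If $v$ is a finite place of a number field $F$, then $\cO_v$, $\varpi_v$ and $k(v)$ denote the ring of integers, a uniformizer and the residue field of $F_v$, and $q_v = \# k(v)$. A hat denotes the finite adelic points of an algebra. If $L$ is a local field, then $L^{\ur}$ is its maximal unramified extension, and $L\langle n \rangle$ is the finite extension generated by all $n$th roots of all elements of $L$.

\paragraph*{Bounded families.} A family of number fields is \emph{bounded at the prime $t$} if one finite extension $L_t$ of $\Q_t^{\ur}$ contains the image in $\overline{\Q}_t$ of every embedding of every member. It is \emph{bounded} if this holds for all $t$, with $L_t = \Q_t^{\ur}$ for almost all $t$.

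By Krasner's lemma and weak approximation, any finite number of such fields $L_t$ are contained in the fields $K \Q_t^{\ur}$, for a single totally imaginary Galois number field $K$. It follows that \emph{every bounded family is contained in $K^{\ur}$ for some $K$.} If we assume at $t = 3$ only that the members are tamely ramified, then the family is contained in a field $K'$ as in Theorem \ref{tame}.

\paragraph*{Automorphic representations.} Let $F$ be totally real of odd degree. We consider cuspidal automorphic representations $\pi$ of $\GL_2$ over $F$, of parallel weight $2$ and trivial central character. They are tempered \cite{Bla}. Having fixed $\overline{\Q}_5 \cong \C$, we write $r(\pi) : G_F \to \GL_2(\overline{\Q}_5)$ for the associated representation, of determinant $\epsilon^{-1}$. It satisfies local-global compatibility at every finite place \cite{Car2}, \cite{Sai}.

If $L$ is a local field and $U \subset \GL_2(L)$ is an open subgroup, then the irreducible admissible representations with a non-zero $U$-fixed vector have only finitely many inertial types.

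\section{Some group theory}\label{sec_groups}

\subsection{A lemma on power series}

Let $n \geq 6$. Let $\cR$ be the algebra of non-commutative power series over $\F_3$ in letters $a_i, b_i$ ($i \in \Z/n\Z$), modulo the relations $a_i^3 = b_i^3 = 0$. It has a topological basis of \emph{reduced} words, those which do not contain three equal consecutive letters. The \emph{support} of an element of the maximal ideal is the set of letters which occur in its linear term.

\begin{lemma}\label{series}
For $i \in \Z/n\Z$, let $x_i, y_i, z_i$ be elements of the maximal ideal of $\cR$ with respective supports
\[ \{ b_i, b_{i+1} \}, \qquad \{ a_{i-2}, a_{i-3} \}, \qquad \{ a_i, b_{i+4}, b_{i+5} \}. \]
Let $I$ be the closed two-sided ideal generated by the elements $[a_i, x_i]$, $[y_i, b_i]$ and $z_i^3$. Then no element with support $\{ a_0, a_1 \}$ is nilpotent modulo $I$.
\end{lemma}

\begin{proof}
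The \emph{pattern} of a word is obtained by replacing each $a_i$ by $\mathsf A$ and each $b_i$ by $\mathsf B$. Order patterns by length, and then lexicographically with $\mathsf A < \mathsf B$. This order is compatible with concatenation, and $\cR = \prod_w \cR_w$ is graded by patterns. The \emph{initial form} of a non-zero element is its non-zero component of least pattern.

Let $\cA$ and $\cB$ be the subalgebras generated by the $a_i$ and by the $b_i$. Their augmentation ideals are $\bigoplus_i \cA a_i$ and $\bigoplus_j b_j \cB$. The left annihilators in $\cA$ of $a_i$ and $a_i^2$ are $\cA a_i^2$ and $\cA a_i$. Hence a linear form in $\cA$ which involves two letters has zero left annihilator. The same holds for right annihilators in $\cB$.

Each of the $3n$ generators $r$ of $I$ has initial form $u_r v_r$, with $u_r \in \cA$ and $v_r \in \cB$. In the three cases $(u_r, v_r)$ has the shape
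\[ (a_i, \beta), \qquad (\alpha, b_i), \qquad (a_i^2, \beta), \]
where $\alpha$ and $\beta$ denote linear forms in two letters. The space $\cA u_r \otimes v_r \cB$ lies in the sum of two of the spaces $\cA a_i \otimes b_j \cB$, with $j - i$ in $\{0,1\}$, $\{2,3\}$, $\{4,5\}$ respectively. No pair $(i,j)$ is used twice, so
\begin{equation}\label{direct}
\text{the sum } \sum_r \cA u_r \otimes v_r \cB \subset \cA \otimes \cB \text{ is direct.}
\end{equation}

A \emph{term} is a formal expression $X r Y$, where $X, Y$ are reduced words. Its \emph{weight} is the concatenation of the patterns of $X$, $u_r v_r$ and $Y$. Let $I_w$ (resp.\ $I_{>w}$) be the closed span in $\cR$ of the terms of weight $\geq w$ (resp.\ $> w$). We claim that an element of $I_w$ whose component in $\cR_w$ vanishes lies in $I_{>w}$.

To see this, we determine the linear relations among the products $X u_r v_r Y$ of weight $w$. Cut $w$ at every occurrence of $\mathsf{BA}$. Then $\cR_w$ is the tensor product of the spaces attached to the pieces, and each term is attached to the piece which contains $u_r v_r$. By \eqref{direct}, the relations among terms attached to a single piece are spanned by those with $X u_r = 0$ or $v_r Y = 0$. Choose in each tensor factor a complement to the subspace \eqref{direct}. One then sees that the remaining relations are spanned by the elements
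\[ X r Z (u_{r'} v_{r'}) Y - X (u_r v_r) Z r' Y = X (r - u_r v_r) Z r' Y - X r Z (r' - u_{r'} v_{r'}) Y. \]
The right-hand side lies in $I_{>w}$.

By the description of the annihilators, the terms with $X u_r = 0$ or $v_r Y = 0$ are multiples of the left-hand sides of the following identities:
\begin{align*}
a_i^2 r &= - a_i r a_i - r a_i^2 && \text{if } r = [a_i, x_i], \\
r b_i^2 &= - b_i r b_i - b_i^2 r && \text{if } r = [y_i, b_i], \\
c\, a_i r &= r z_i - (z_i - c\, a_i) r && \text{if } r = z_i^3.
\end{align*}
Here $c \neq 0$ is the coefficient of $a_i$ in $z_i$. In each case every term on the right has larger weight than the term on the left. This proves the claim.

Suppose that $f \in I$ has an initial form of pattern $w$. Applying the claim to the finitely many smaller patterns gives $f \in I_w$. As $f \notin I_{>w}$, there is a term of weight $w$, so $w$ contains $\mathsf{AB}$. On the other hand, if $y$ has support $\{ a_0, a_1 \}$ and linear term $\alpha$, then $y^m$ has initial form $\alpha^m \neq 0$, of pattern $\mathsf A^m$. Thus $y^m \notin I$.
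\end{proof}

\subsection{Braids modulo $p$}

Let $n$ be a positive multiple of $5$ and let $p \geq 7$ be prime. Let $\cP$ be the scheme over $\Z[1/5p]$ of monic separable polynomials $f$ of degree $n$. The curves $C_f : y^5 = f(z)$ form a smooth projective family over $\cP$. The braid group $\Br_n = \pi_1(\cP(\C))$ acts on $H = H^1(C_f, \F_p)$ and on the roots of $f$.

\begin{lemma}\label{braid}
The image of $\Br_n$ in $\GL(H) \times S_n$ contains $1 \times A_n$.
\end{lemma}

\begin{proof}
The intersection of the image with $1 \times S_n$ is normal in $S_n$, so it is enough to show that it is non-trivial. If it is trivial, then the image $P$ of $\Br_3 \subset \Br_n$ in $\GL(H)$ surjects onto $S_3$. In particular, $P$ has a non-central chief factor of order $3$.

The eigenspaces of $\mu_5$ on $H^1(C_f, \C)$ are, up to twist and duality, subquotients of the Burau representation at primitive fifth roots of unity (see \cite{McM}). The composition factors of $H \otimes \overline{\F}_p$ as a $\Br_3$-module are therefore characters and twists of the representations
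\[ \sigma_1 \mapsto \begin{pmatrix} -\zeta & 1 \\ 0 & 1 \end{pmatrix}, \qquad \sigma_2 \mapsto \begin{pmatrix} 1 & 0 \\ \zeta & -\zeta \end{pmatrix}, \]
where $\zeta \in \overline{\F}_p$ has order $5$. These are irreducible, because $1 + \zeta + \zeta^2 \neq 0$. The projective image of each is generated by two elements of order $10$, so it is not dihedral, $A_4$, $S_4$ or $A_5$. By Dickson's theorem it is $\PSL_2(\F_{p^a})$ or $\PGL_2(\F_{p^a})$ for some $a$.

Thus, modulo a normal $p$-subgroup, $P$ is a subdirect product of groups whose chief factors are all central or non-abelian. This is a contradiction.
\end{proof}

\section{Auxiliary fields and curves}\label{sec_aux}

\subsection{A tower of totally real fields}

\begin{prop}\label{tower}
Let $T$ and $\Theta$ be disjoint finite sets of primes. There is a Galois pro-$3$ extension $F_\infty / \Q$ satisfying the following conditions.
\begin{enumerate}
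\item Only finitely many primes ramify in $F_\infty$. They lie outside $T \cup \Theta \cup \{3\}$ and have ramification index $3$.
\item Each prime of $T$ has residue degree $1$ or $3$.
\item Each prime of $\Theta$ has infinite residue degree.
\end{enumerate}
\end{prop}

\begin{proof}
Enlarge $T$ so that $T = \{ t_i : i \in \Z/n\Z \}$ has $n \geq 6$ elements. We will choose a prime $\lambda(x) \equiv 1 \bmod 3$, outside $T \cup \Theta$, for each letter $x \in \{ a_i, b_i \}$. Say that the \emph{support} of a prime $t$ is the set of letters $x$ such that $t \neq \lambda(x)$ and $t$ is not a cube modulo $\lambda(x)$. We require that $\lambda(a_i)$, $\lambda(b_i)$ and $t_i$ have the supports of the elements $x_i$, $y_i$ and $z_i$ of Lemma \ref{series}, and that each prime of $\Theta$ has support $\{ a_0, a_1 \}$.

Choose the primes $\lambda(x)$ one at a time. The requirements on each new prime are splitting conditions in cubic extensions of $\Q(\mu_3)$ of two kinds. The first kind is generated by $t^{1/3}$, where $t$ is in $T \cup \Theta$ or has already been chosen. The second kind is generated by the cubic subfield of $\Q(\mu_\lambda)$, where $\lambda$ has already been chosen. The extensions of each kind are independent, and complex conjugation acts on the two kinds with opposite signs. So the Chebotarev density theorem provides the new prime.

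Let $G$ be the Galois group of the maximal pro-$3$ extension of $\Q$ unramified outside the primes $\lambda(x)$. By Koch's theorem (\cite[Ch.\ 11]{Koc}, see also \cite{Lab}), $G$ has a presentation with generators $\tau_x$ and relations $\tau_x^{\lambda(x) - 1} [\tau_x^{-1}, \phi_x^{-1}] = 1$. Here $\tau_x$ generates an inertia group at $\lambda(x)$, and $\phi_x$ is a Frobenius lift whose $\tau_x$-coordinate in the Frattini quotient is zero. Let $\phi_t$ be a Frobenius element at $t \in T \cup \Theta$. By class field theory, the non-zero coordinates of any of these Frobenius elements in the Frattini quotient are given by the support of the corresponding prime.

Define $F_\infty$ by imposing the further relations $\tau_x^3 = 1$ and $\phi_t^3 = 1$ for $t \in T$. Then (1) and (2) hold. Writing $\tau_x = 1 + x$ identifies $\F_3[[\Gal(F_\infty/\Q)]]$ with an algebra $\cR / I$ as in Lemma \ref{series}. If $t \in \Theta$, that lemma gives $\phi_t^{3^j} - 1 = (\phi_t - 1)^{3^j} \neq 0$ for all $j$. This proves (3).
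\end{proof}

A \emph{layer} of $F_\infty$ is a subfield $F \neq \Q$ which is finite and Galois over $\Q$. The layers are totally real, and they form a bounded family with bounded root discriminant. In each layer, the number of places above any place of $\Q$ is odd.

\subsection{Curves over finite fields}

If $A$ is a finite subset of a field and $5 \mid \# A$, we write $C_A$ for the smooth projective curve $y^5 = \prod_{a \in A} (z - a)$.

\begin{prop}\label{curves}
Let $p \geq 7$ and $q \notin \{ 5, p \}$ be primes, and let $m \geq 1$ be prime to $3$. For all sufficiently large $j$, setting $Q = q^{3^j}$, there is a non-empty subset $A \subset \F_Q$ with $5 \mid \# A$ such that the order of the Frobenius of $\F_Q$ on $H^1(C_{A, \overline{\F}_q}, \F_p)$ is divisible by $m$.
\end{prop}

\begin{proof}
By Zsigmondy's theorem there is a prime $n_0 > \max(p, q)$ such that the order of $q$ modulo $n_0$ is divisible by $m$. Let $n = 25 n_0^2$ and $f_0 = z^n - 1$. Let $(g, \pi) \in \GL(H) \times S_n$ be the Frobenius element of $f_0 \in \cP(\F_Q)$.

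The group $\mu_n$ acts faithfully on $C_{f_0}$ through the coordinate $z$. Since $p \geq 3$ and the genus is at least $2$, it also acts faithfully on $H$. Conjugation by $g$ raises elements of $\mu_n$ to the power $Q^{\pm 1}$. So the order of $g$ is divisible by the order of $Q$ modulo $n$, and hence by $m$. By Zolotarev's lemma the sign of $\pi$ is the Jacobi symbol $(Q/n)$, which is $1$ because $n$ is a square.

The space of ordered configurations of $n$ points in $\mathbb A^1$ is the complement of a relative normal crossings divisor in a smooth proper $\Z$-scheme. By Abhyankar's lemma and specialization of tame fundamental groups \cite[Exp.\ XIII]{SGA1}, the geometric monodromy group of $H$ on this space is the same in characteristic $q$ as over $\C$. The same is then true of the geometric monodromy group of $\cP$ in $\GL(H) \times S_n$. By Lemma \ref{braid}, $(g, 1)$ lies in the same coset of this group as $(g, \pi)$.

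For large $Q$, the Chebotarev density theorem for varieties over finite fields \cite[\S 9.7]{KS} gives $f \in \cP(\F_Q)$ with Frobenius conjugate to $(g, 1)$. We take $A$ to be the set of roots of $f$.
\end{proof}

\subsection{An elliptic curve}

Let $\Sigma = \{ 2, 3, 5, 7, 11, 13 \}$.

\begin{lemma}\label{elliptic}
There is an elliptic curve $E / \Q$, with split multiplicative reduction at each prime of $\Sigma$, such that $H^1(E_{\overline{\Q}}, \F_5)$ has semisimplification $\chi_1 \oplus \chi_2$, where:
\begin{enumerate}
\item at the primes $3$ and $7$, $\chi_1$ restricts to $1$ and $\chi_2$ restricts to $\overline{\epsilon}^{-1}$;
\item at the primes $2$ and $13$, $\chi_1$ restricts to $\overline{\epsilon}^{-1}$ and $\chi_2$ restricts to $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The curve $X_0(5)$ has a rational parameter $h$ such that the corresponding pair $(E, C)$ satisfies
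\[ j(E) = (h^2 + 10 h + 5)^3 / h, \qquad j(E/C) = (h^2 + 250 h + 3125)^3 / h^5. \]
Take $h = (3 \cdot 7) / (2 \cdot 5 \cdot 11 \cdot 13)$. The valuations of these two $j$-invariants are $(-1, -5)$ at $3$ and $7$, and $(-5, -1)$ at the other primes of $\Sigma$. After a quadratic twist, $E$ is a Tate curve at each prime of $\Sigma$. The valuations show that $C$ is its subgroup $\mu_5$ at $3$ and $7$, and is a complement to $\mu_5$ at $2$ and $13$. If $\xi$ is the character of $C$, we take $\chi_1 = \xi \overline{\epsilon}^{-1}$ and $\chi_2 = \xi^{-1}$.
\end{proof}

The primes $2, 3, 7, 13$ are chosen because they are congruent to $\pm 2$ modulo $5$. The prime $11$ serves only to make $\# \Sigma$ even.

\section{Shimura curves and Mumford curves}\label{sec_shimura}

\subsection{Mumford curves}\label{sec_mumford}

Let $L$ be a finite extension of $\Q_t$, with uniformizer $\varpi$. Let $\Omega$ be Drinfeld's upper half plane over $L$, and let $\cT$ be the Bruhat--Tits tree. By a \emph{lattice} we mean a discrete, cocompact, torsion-free subgroup $\Gamma \subset \PGL_2(L)$ whose elements have determinant of even valuation. We refer to \cite{FvdP} for the following facts.

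The quotient $X = \Gamma \backslash \Omega$ is a smooth projective curve over $L$. It has a semistable model whose dual graph is $\cG = \Gamma \backslash \cT$. Each component of the special fibre is a projective line whose nodes are exactly its rational points. The Jacobian of $X$ is the quotient of a split torus by a discrete group of $L$-points, so its $n$-torsion is rational over $L \langle n \rangle$. If $t \neq 5$, there is a $G_L$-equivariant exact sequence
\begin{equation}\label{residue}
0 \to H^1(\cG, \F_5) \to H^1(X_{\overline{L}}, \F_5) \xrightarrow{\res} H_1(\cG, \F_5)(-1) \to 0.
\end{equation}
The map $\res$ records the restriction of a class to the annulus attached to each oriented edge.

We next bound the ramification of $\Z/5\Z$-covers in residue characteristic $5$, uniformly in $\Gamma$.

\begin{lemma}\label{wild}
Suppose that $t = 5$, and let $p \neq 5$ be prime. There is a finite extension $L' / L^{\ur}$ with the following property. For every lattice $\Gamma$, every $\Z/5\Z$-torsor over $(\Gamma \backslash \Omega)_{\overline{L}}$ has a model $Y$ over $L'$ such that $G_{L'}$ acts trivially on $H^1(Y_{\overline{L}}, \F_p)$.
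\end{lemma}

\begin{proof}
Let $L_1$ be the compositum of $L \langle 5 \rangle$ with the unramified quadratic extension of $L$. The curve $X = \Gamma \backslash \Omega$ has an $L_1$-point, and $G_{L_1}$ acts trivially on $H^1(X_{\overline{L}}, \F_5)$. So each torsor has a model $Y$ over $L_1$, which we may regard as a $\mu_5$-torsor.

Let $V \subset \Omega$ be the affinoid lying above the base vertex of $\cT$, or above a closed edge containing it. We claim that the restriction map
\[ H^1(\Omega_{L_1}, \mu_5) \to H^1(V_{L_1}, \mu_5) \]
has finite image. Using an element of $\GL_2(\cO_{L_1})$, choose a coordinate $z$ for which $\infty$ lies above the base vertex. The affinoid above the ball of radius $n$ is then
\[ V_n = \{ z : |z - a_i| \geq |\varpi|^n \text{ for all } i \} \]
for finitely many $a_i \in \cO_{L_1}$, and $V \subset V_1$. The Picard group of $V_n$ is trivial, so a $\mu_5$-torsor on $V_n$ is given by the fifth root of a unit. Every unit has the form
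\[ c \prod_i (z - a_i)^{n_i} (1 + h), \qquad c \in L_1^\times, \quad \sum_i n_i = 0, \quad h(\infty) = 0, \quad \| h \|_{V_n} < 1 \]
(see \cite[Ch.\ 2]{FvdP}). The Mittag-Leffler expansion of $h$ in positive powers of the functions $\varpi^n / (z - a_i)$ shows that $\| h \|_V \leq |\varpi|^{n-1}$. If $n$ is large enough in terms of $L$, then $1 + h$ is a fifth power on $V$. The claim follows.

The affinoids above the closed edges of $\Gamma \backslash \cT$ cover $X$. Their intersections are disjoint unions of affinoids above vertices. Each of these affinoids is identified by an element of $\PGL_2(L)$ with some $V$ as above, and the restriction of $Y$ to it extends to $\Omega$. Hence the inverse images of these affinoids in $Y$ belong to a finite list of smooth affinoid curves over $L_1$, independent of $\Gamma$ and $Y$.

The geometric cohomology of each curve in the list, with coefficients in $\F_p$, is a finite discrete Galois module \cite{Hub}. Choose a finite extension $L_2 / L_1$ which trivializes all of these modules. By the \v{C}ech spectral sequence, $G_{L_2}$ acts trivially on both graded pieces of a two-step filtration of $H^1(Y_{\overline{L}}, \F_p)$. It therefore acts through an elementary abelian $p$-group. We take $L'$ to be the extension of $L_2^{\ur}$ of degree $p$.
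\end{proof}

\subsection{Shimura curves}\label{sec_setup}

We make the following choices, in order. They remain in force throughout the paper, except in \S \ref{sec_tame}.
\begin{itemize}
\item $E$ is the curve of Lemma \ref{elliptic}, and $N$ is $17$ times the prime-to-$\Sigma$ part of its conductor.
\item $s$ is a prime which is not in $\Sigma$ and does not divide $N$.
\item $S$ is the union of $\Sigma$ and the set of prime divisors of $Ns$.
\item $F_\infty$ is the field given by Proposition \ref{tower} for $\Theta = \{ 2, 3 \}$ and $T = S - \Theta$.
\end{itemize}

Let $F$ be a layer, of degree $d$. The number of places of $F$ above $\Sigma$ is even. Let $B$ be a quaternion algebra over $F$ ramified exactly at these places and at $d - 1$ real places, and let $\cO_B$ be a maximal order. For $k \geq 0$ set
\[ U_k = \widehat{F}^\times \cdot \{ u \in \widehat{\cO}_B^\times : u \equiv 1 \bmod N s^k \}. \]
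Let $X_k$ be the Shimura curve over $F$ of level $U_k$, that is, the quotient of the curve of principal level $N s^k$ by the action of the centre. The image of $U_k$ in $\PGL_2(F_w)$ is torsion-free for $w \mid 17$. So all the arithmetic groups below are torsion-free modulo their centres, and the geometric components of $X_k$ have genus at least $2$.

\begin{theorem}\label{facts}
The curves $X_k$ have the following properties.
\begin{enumerate}
\item $H^1(X_{k, \overline{F}}, \overline{\Q}_5) \cong \bigoplus_\pi r(\pi) \otimes \pi_B^{U_k}$, the sum being over the representations $\pi$ of \S \ref{sec_notation} which have a Jacquet--Langlands transfer to $B^\times$, with finite part $\pi_B$.
\item The geometric components are defined over an abelian extension of $F$ of exponent dividing $2$, unramified at the finite places not dividing $Ns$.
\item $X_k$ has good reduction at every finite place not above $S$.
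\item Let $v$ lie above $\Sigma$, and let $F_v'$ be the unramified quadratic extension of $F_v$. Let $D$ be the totally definite quaternion algebra which is split at $v$ and agrees with $B$ at the other finite places. Then
\[ (X_k \otimes F_v')^{\mathrm{an}} \cong D^\times \backslash \big( \Omega_{F_v'} \times \Z/2\Z \times \widehat{D}^{v, \times} / U_k^v \big), \]
where $\Omega$ is the upper half plane over $F_v$ and $D^\times$ acts on $\Z/2\Z$ through $\val_v \circ \Nrd$. These isomorphisms are compatible with Hecke translation away from $v$.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite{Car2} for (1) and \cite{Car1} for (2) and (3); good reduction passes to quotient curves \cite{LL}. Part (4) is the theorem of \v{C}erednik and Drinfeld \cite{Cer}, \cite{Dri}, in the form given in \cite{BZ} and \cite{Var}. Since $U_k$ contains the centre, the square of Frobenius acts trivially in the descent datum.
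\end{proof}

Thus $X_k \otimes F_v'$ is the base change of a disjoint union of curves $\Gamma \backslash \Omega$, for lattices $\Gamma \subset \PGL_2(F_v)$. If $v \nmid 5$, we obtain a sequence \eqref{residue} for $X_k$ which is $G_{F_v'}$-equivariant.

\subsection{Eisenstein classes}

Let $(\chi, p, q)$ be one of the two triples
\[ (\chi_1, 7, 2), \qquad (\chi_2, 13, 3). \]
In either case $\chi$ restricts to $1$ at $p$ and to $\overline{\epsilon}^{-1}$ at $q$. Let $\Psi_k \subset H^1(X_{k, \overline{F}}, \F_5)$ be the subspace on which $G_F$ acts by $\chi$.

\begin{lemma}\label{exists}
For each layer $F$, we have $\Psi_0 \neq 0$ for at least one of the two triples.
\end{lemma}

\begin{proof}
The curve $E$ is modular \cite{BCDT} and does not have complex multiplication. Its base change to the soluble extension $F$ is cuspidal, and is Steinberg at the places above $\Sigma$. By Theorem \ref{facts}(1), the irreducible $G_F$-module $W = H^1(E_{\overline{F}}, \Q_5)$ embeds in $H^1(X_{0, \overline{F}}, \Q_5)$. The lattice $\Lambda = W \cap H^1(X_{0, \overline{F}}, \Z_5)$ is saturated, so $\Lambda / 5 \Lambda$ embeds in $H^1(X_{0, \overline{F}}, \F_5)$. Its semisimplification is $\chi_1 \oplus \chi_2$, so it contains one of these two characters.
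\end{proof}

\begin{lemma}\label{mazur}
Let $k \geq 0$. At each place above $p$, the map $\res$ vanishes on $\Psi_k$. At each place above $q$, it is injective on $\Psi_k$.
\end{lemma}

\begin{proof}
Let $v$ be such a place. Its residue degree is odd, so $q_v^2 \equiv -1 \bmod 5$. The Frobenius of $F_v'$ therefore acts by $1$ on the first term of \eqref{residue} and by $-1$ on the last. It acts on $\Psi_k$ by $1$ if $v \mid p$, and by $-1$ if $v \mid q$.
\end{proof}

\subsection{Prescribing residues}

Let $v \mid q$, and identify $\F_5(-1)$ with $\F_5$. Let $\St$ be the space of functions $\bbP^1(k(v)) \to \F_5$ with sum zero. The residues of a class at the nodes of one component of the special fibre at $v$ form an element of $\St$. The group $\SL_2(k(v))$ has order prime to $5$ and is $2$-transitive on $\bbP^1(k(v))$, so it acts irreducibly on $\St$.

\begin{prop}\label{prescribe}
There is an integer $k$, independent of $F$, with the following property. If $\Psi_0 \neq 0$ and $v \mid q$, then there is a component of the special fibre of $X_k$ at $v$ for which the residue map $\Psi_k \to \St$ is surjective.
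\end{prop}

\begin{proof}
Let $D$ be as in Theorem \ref{facts}(4), and let $x_0$ be the base vertex of $\cT$. An element $g \in \widehat{D}^\times$ determines a vertex $(g_v x_0, \val_v \det g_v, g^v)$ of the dual graph of each $X_k$, and identifies the edges at this vertex with $\bbP^1(k(v))$. Every edge has an endpoint of this form.

Choose a non-zero $\psi_0 \in \Psi_0$, and let $c(g) \in \St$ be its residue at the vertex $g$. Then
\[ c(\gamma g u) = u_v^{-1} c(g) \qquad (\gamma \in D^\times, \ u \in U_0^v \times F_v^\times \GL_2(\cO_v)), \]
and $c \neq 0$ by Lemma \ref{mazur}. Let $U' = U_0^v \times F_v^\times (1 + \varpi_v M_2(\cO_v))$. Then $c$ is a function on the finite set $Z = D^\times \backslash \widehat{D}^\times / U'$.

Eichler's mass formula \cite[Ch.\ 26]{Voi} gives
\[ \# Z \leq (N q)^{4d} \cdot 2^{1-d}\, |\zeta_F(-1)|\, h_F \prod_{w \mid \Sigma} q_w. \]
If $\Delta_F$ is the discriminant of $F$, then $|\zeta_F(-1)| \leq \Delta_F^{3/2}$ by the functional equation, and $h_F \leq \Delta_F \zeta(2)^d$ by Minkowski's bound. The layers have bounded root discriminant, so $\# Z \leq C^d$ for a constant $C$ which is independent of $F$, $q$ and $v$. Choose an even integer $k$ such that $(k+1) s^{-k/2} < C^{-1}$.

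Set
\[ \Xi = \prod_{w \mid s} \GL_2(\cO_w) \diag(s^k, 1) \GL_2(\cO_w), \]
and let $\mathsf T$ be the operator on $\ell^2(Z)$ which averages over right translation by $\Xi$. The one-dimensional automorphic representations contributing to $\ell^2(Z)$ are the characters $\eta \circ \Nrd$ which are trivial on $D^\times U'$. They form a group of exponent dividing $2$. Since $k$ is even, $\mathsf T$ fixes them. Their span is the space of functions which are constant on the classes of the equivalence relation that they define on $Z$.

By the Jacquet--Langlands correspondence and temperedness, the norm of $\mathsf T$ on the orthogonal complement of this span is at most
\[ \prod_{w \mid s} (k+1) q_w^{-k/2} \leq \big( (k+1) s^{-k/2} \big)^d < 1 / \# Z. \]
If $x, y \in Z$ are equivalent, the projection of the indicator function $1_y$ to the span has value at least $1/\#Z$ at $x$. Hence $(\mathsf T 1_y)(x) > 0$.

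Now choose $g$ with $c(g) \neq 0$. For any $u \in \SL_2(\cO_v)$, the images of $g$ and $gu$ in $Z$ are equivalent. So there is $h \in \Xi$ with $c(gh) = c(gu) = u^{-1} c(g)$. By irreducibility, the vectors $c(gh)$, $h \in \Xi$, span $\St$.

For $h \in \Xi$ we have $h^{-1} U_k h \subset U_0$. Translation by $h$ thus defines a morphism $X_k \to X_0$ over $F$. The pullback of $\psi_0$ lies in $\Psi_k$, and its residue at the vertex $g$ is $c(gh)$. This proves the proposition.
\end{proof}

\section{Galois theory}\label{sec_galois}

Fix one of the triples $(\chi, p, q)$, and an integer $k$ as in Proposition \ref{prescribe}. For a layer $F$, write $X = X_k$ and $\Psi = \Psi_k$. For $\psi \in \Psi$, let $Y_\psi \to X_{\overline{F}}$ be the corresponding $\Z/5\Z$-torsor.

Let $\cH$ be the finite set of pairs $(\psi, [x])$, where $\psi \in \Psi$ and $[x]$ is an element of $H^1(Y_\psi, \F_p)$ taken modulo automorphisms of the torsor. The group $G_F$ acts on $\cH$ by transport of structure. We define $M(F)$ to be the finite extension of $F$ cut out by the actions on $\cH$ and on $\pi_0(X_{\overline{F}})$.

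\subsection{Ramification}

\begin{prop}\label{bounded}
As $F$ runs through the layers, the fields $M(F)$ form a bounded family.
\end{prop}

\begin{proof}
Fix a prime $t$. An embedding $\overline{\Q} \to \overline{\Q}_t$ determines a place $w$ of $F$. We must find a finite extension $L / \Q_t^{\ur}$, independent of $F$ and of the embedding, which contains the image of $M(F)$.

We first choose $L$ so that it contains $F_w$, trivializes $\chi$, and is a field of definition of the components of $X$. This is possible by Proposition \ref{tower} and Theorem \ref{facts}(2), with $L = \Q_t^{\ur}$ for almost all $t$. As $L$ has cohomological dimension at most $1$, each torsor $Y_\psi$ has a model over $L$. It now suffices to show that, after a uniform enlargement of $L$, each $Y_\psi$ has a model $Y$ such that $G_L$ acts trivially on $H^1(Y_{\overline{L}}, \F_p)$.

\emph{Suppose that $t \notin S$.} Then $X$ has good reduction. By smooth and proper base change, $Y_\psi$ comes from an \'etale torsor over the smooth model. This torsor is smooth and proper, so no enlargement is needed.

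\emph{Suppose that $t = 5$.} There are only two possibilities for $F_w$, and we apply Theorem \ref{facts}(4) and Lemma \ref{wild}.

\emph{Suppose that $t = p$.} There are again two possibilities for $F_w$. By Lemma \ref{mazur}, $\psi$ comes from the dual graph. So $Y_\psi$ has a model which is a disjoint union of curves $\Gamma' \backslash \Omega$, for lattices $\Gamma' \subset \PGL_2(F_w)$. It is enough that $L$ contain $F_w \langle p \rangle$.

\emph{Suppose that $t \in S - \{ 5, p \}$.} We claim that $X$ has semistable reduction over a uniform $L$. If $t \in \Sigma$, this follows from Theorem \ref{facts}(4). If $t \mid Ns$, there are two possibilities for $F_w$, and the level at $w$ is fixed. So only finitely many inertial types at $w$ occur in Theorem \ref{facts}(1). After a uniform enlargement, $G_L$ acts unipotently on $H^1(X_{\overline{L}}, \Q_5)$. The claim then follows from the criterion of Grothendieck and Deligne--Mumford \cite{DM}.

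Let $\varpi$ be a uniformizer of $L$. Over $L(\varpi^{1/5})$, normalize the semistable model of $X$ in $Y$. By Abhyankar's lemma and purity, the result is \'etale away from the nodes. At a node $xy = \varpi^a$ it is either \'etale or given by $x^{1/5}$. It is therefore semistable (cf.\ \cite{LL}). Inertia then acts on $H^1(Y_{\overline{L}}, \F_p)$ through its tame quotient of order $p$, and it is enough to replace $L$ by $L(\varpi^{1/5p})$.
\end{proof}

\subsection{Residue degrees}

Fix an embedding $\overline{\Q} \to \overline{\Q}_q$. Let $\Fr$ be the $q$-power automorphism of $\overline{\F}_q$. Define $\nu : G_{\Q_q} \to \widehat{\Z}$ by requiring that $\sigma$ act on $\overline{\F}_q$ as $\Fr^{\nu(\sigma)}$.

\begin{prop}\label{degree}
Let $m \geq 1$ be prime to $3$. Let $F$ be a layer with $\Psi_0 \neq 0$, whose residue degree at $q$ is sufficiently large in terms of $m$. If $\sigma \in G_{\Q_q}$ fixes $M(F)$, then $20\, \nu(\sigma) \in m \widehat{\Z}$.
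\end{prop}

\begin{proof}
Let $v$ be the place of $F$ determined by the embedding. Its residue degree $f$ is a power of $3$. Choose $A \subset k(v)$ as in Proposition \ref{curves}. The indicator function of $A$ lies in $\St$, because $5 \mid \# A$. By Proposition \ref{prescribe}, it is the residue of some $\psi \in \Psi$ on some component of the special fibre.

Let $\cX$ be the semistable model of $X \otimes \overline{\Q}_q$ given by the uniformization, and let $\cY$ be its normalization in $Y_\psi$. As in the previous proof, $\cY$ is semistable. Above the chosen component it is a $\Z/5\Z$-cover of $\bbP^1$, branched exactly at $A$ and with the same monodromy at each point of $A$. This cover is the curve $C_{A, \overline{\F}_q}$. Specialization and restriction give maps
\begin{equation}\label{subquotient}
H^1(Y_\psi, \F_p) \hookleftarrow H^1(\cY_{\overline{\F}_q}, \F_p) \twoheadrightarrow H^1(C_{A, \overline{\F}_q}, \F_p).
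\end{equation}

Let $\tau = \sigma^2$, an element of $G_{F_v'}$. It fixes $\psi$ and the components of $X_{\overline{F}}$. So it lifts to a semilinear automorphism $\widetilde{\tau}$ of $Y_\psi$ which commutes with the automorphisms of the torsor. Since $\tau$ acts trivially on $\cH$, for each $x \in H^1(Y_\psi, \F_p)$ there is an automorphism $\zeta$ of the torsor with $\widetilde{\tau} x = \zeta x$. It follows that $\widetilde{\tau}^{\,5}$ acts trivially on $H^1(Y_\psi, \F_p)$.

The automorphism $\widetilde{\tau}$ extends to $\cY$. Now $\tau$ fixes every component and every node of the special fibre of $\cX$. So $\widetilde{\tau}$ preserves $C_{A, \overline{\F}_q}$, and acts on it as the product of $\Fr^{2 \nu(\sigma)}$ and an element of $\mu_5$. Because $\Fr^{2\nu(\sigma)}$ acts on $\mu_5$ by $\pm 1$, the element $\widetilde{\tau}^{\,10}$ acts as $\Fr^{20 \nu(\sigma)}$.

By \eqref{subquotient}, $\Fr^{20\nu(\sigma)}$ acts trivially on $H^1(C_{A, \overline{\F}_q}, \F_p)$. The order of $\Fr^f$ on this space is divisible by $m$. Therefore $20\, \nu(\sigma) \in f m \widehat{\Z}$.
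\end{proof}

\section{Simple groups with tame ramification}\label{sec_tame}

This section is independent of \S\S \ref{sec_shimura}--\ref{sec_galois}. The use of Hilbert modular forms to construct insoluble fields with little ramification goes back to Demb\'el\'e \cite{Dem}.

\begin{proof}[Proof of Theorem \ref{tame}]
Apply Proposition \ref{tower} with $T = \{ 2, 5, 17 \}$ and $\Theta = \{ 3 \}$. Let $F$ be a layer with a place $v \mid 3$ such that $q_v \geq 27$, and choose a place $w \mid 2$. Let $D$ be the quaternion algebra ramified exactly at the real places and at the places above $5$. It exists because both sets have odd cardinality.

The curve $y^2 = x^3 - x^2 + x$ has conductor $24$, discriminant $-48$, and potentially good reduction at $2$. Inertia at $2$ acts on its Tate module through a subgroup of $\SL_2(\F_3)$. This subgroup acts irreducibly, because the conductor exponent is odd, and has order divisible by $3$, because $3 \nmid \val_2(48)$. It is therefore all of $\SL_2(\F_3)$. Let $\tau_w$ be the type for $\GL_2(\cO_w)$ of the corresponding supercuspidal representation \cite{Hen}.

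Let $\theta$ be a faithful character of $k(v)^\times$. Let $\tau_v$ be the character $\left(\begin{smallmatrix} a & b \\ c & d \end{smallmatrix}\right) \mapsto \theta(a/d)$ of the Iwahori subgroup at $v$. Let $U \subset \widehat{D}^\times$ be the product of $\widehat{F}^\times$ with a compact open subgroup which is Iwahori at $v$, of principal level $17$ above $17$, and maximal elsewhere.

The representation $\tau_v \otimes \tau_w$ is trivial on the centre, so we may view it as a representation of $U / \widehat{F}^\times$. This group acts freely on $D^\times \widehat{F}^\times \backslash \widehat{D}^\times$. Hence some automorphic representation of $D^\times$, trivial at infinity and on the centre, contains $\tau_v \otimes \tau_w$. It is not one-dimensional. Let $\pi$ be its transfer to $\GL_2$, and let $M / F$ be the extension cut out by the projectivization of the semisimple reduction of $r(\pi)$.

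The inertia groups of $M/F$ at $w$ and at $v$ are $A_4$ and a cyclic group of order $(q_v - 1)/2$ respectively. Indeed, these are the projective images of inertia in $r(\pi)$, and their orders are prime to $5$. The first shows that $\Gal(M/F)$ is not dihedral and is not contained in a Borel subgroup. The second shows that it is not $A_4$, $S_4$ or $A_5$. By Dickson's theorem it is $\PSL_2(\F_{5^n})$ or $\PGL_2(\F_{5^n})$, where $5^n + 1 \geq (q_v - 1)/2$. Thus $n \to \infty$ as $F$ grows.

The extension $M/F$ is unramified at the finite places not dividing $2 \cdot 3 \cdot 5 \cdot 17$, and is tamely ramified above $3$. Above $2$ and $17$ only finitely many inertial types occur, and unipotent inertia acts modulo $5$ through a tame quotient of order $5$. So the fields $M$ are bounded at $2$ and $17$.

If $u \mid 5$, then $\pi_u$ is an unramified twist of the Steinberg representation. So $r(\pi)|_{G_{F_u}}$ is a twist of an extension of $1$ by $\epsilon$. By Kummer theory, the completions of $M$ above $u$ lie in $F_u \langle 5 \rangle$. Hence the fields $M$ are bounded at $5$.

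By \S \ref{sec_notation}, there is a Galois number field $K$ such that $K'$ contains all the fields $M$. The group $\Gal(KM/KF)$ is a normal subgroup of $\Gal(M/F)$ of index at most $[K:\Q]$. For large $n$ it therefore contains $\PSL_2(\F_{5^n})$. Since $KF/K$ is Galois, this group is a composition factor of $\Gal(K'/K)$.
\end{proof}

\section{Deduction of the main theorem}\label{sec_main}

We return to the choices made in \S \ref{sec_setup}, and prove Theorem \ref{main} in the following form.

\begin{theorem}\label{final}
There exist a number field $K$, Galois over $\Q$, and a prime $q \in \{ 2, 3 \}$ such that every prime of $K^{\ur}$ above $q$ has residue field $\overline{\F}_q$.
\end{theorem}

\begin{proof}
Write $F_\infty$ as an increasing union of layers $F_1 \subset F_2 \subset \cdots$. By Lemma \ref{exists}, after passing to a subsequence we can assume that a single triple $(\chi, p, q)$ has $\Psi_0 \neq 0$ for every $F_i$. By Proposition \ref{bounded} and \S \ref{sec_notation}, there is a totally imaginary Galois number field $K$ such that $M(F_i) \subset K^{\ur}$ for all $i$.

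The field $K^{\ur}$ is Galois over $\Q$. So it is enough to show that any $\sigma \in G_{\Q_q}$ which fixes $K^{\ur}$ satisfies $\nu(\sigma) = 0$.

The element $\sigma$ fixes $F_\infty$, in which $q$ has residue degree $3^\infty$. Hence the component of $\nu(\sigma)$ in $\Z_3$ is zero. Proposition \ref{degree}, applied to $F_i$ for large $i$, shows that $20\, \nu(\sigma)$ is divisible by every positive integer prime to $3$. Hence the other components of $\nu(\sigma)$ are zero as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
The group $\Gal(K^{\ur}/K)$ contains $\widehat{\Z}$, so its Sylow subgroups are infinite. For each $m$, some finite quotient $\Gal(L/K)$ contains a cyclic subgroup of order $m$. The fixed field of this subgroup has an everywhere unramified cyclic extension of degree $m$. By class field theory, it has an ideal class of order $m$.
\end{proof}

\end{document}
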